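\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{detineq}{Determinant inequality}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\title[Planar orthogonal polynomials via Laplacian growth]
{Szeg\H o asymptotics of planar orthogonal polynomials via Laplacian growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Szeg\H o theorem for polynomials orthogonal in the plane with respect
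to $e^{-2nQ}d\mu$. The field $Q$ is any confining function with locally bounded
Laplacian. The measure $\mu$ has a density with integrable logarithm and an
arbitrary singular part. Nothing is assumed about the droplets, which may have
rough boundaries and infinitely many components. We find the strong asymptotics
for all but $o(n)$ of the degrees $m\le Tn$. This is possible because the exterior
of the droplet turns out to be a Parreau--Widom domain at almost every moment of
its growth.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\mu=w\,dA+\mu_s$ be a positive measure on $\C$, where $dA$ is the area and
$\mu_s$ is any singular measure. Let $Q$ be a continuous real function such that
$$
\rho=\frac{\Delta Q}{2\pi}\in L^\infty_{\rm loc}(\C),\qquad
\lim_{z\to\infty}\frac{Q(z)}{\log|z|}=+\infty,\qquad
\int e^{-aQ}\,d\mu<\infty\ \text{ for some }a>0 .
$$
Put $\|P\|_n^2=\int|P|^2e^{-2nQ}d\mu$. We denote by $P_{m,n}(z)=z^m+\dots$ the monic
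orthogonal polynomials for this norm, and by $p_{m,n}=P_{m,n}/\|P_{m,n}\|_n$ the
orthonormal ones.

For $\tau>0$, let $V_\tau$ be the largest subharmonic minorant of $Q$ that is at
most $\tau\log|z|+O(1)$ at infinity. The compact set $S_\tau=\{V_\tau=Q\}$ is the
\emph{droplet} at time $\tau$. It is classical (see \cite{ST,HM}) that $V_\tau$ is
continuous and
$$
\sigma_\tau:=\frac{\Delta V_\tau}{2\pi}=1_{S_\tau}\rho\,dA,\qquad
V_\tau(z)=\tau\log|z|+F(\tau)+o(1)\quad(z\to\infty).
$$
Let $\Omega_\tau$ be the component of $\widehat\C\setminus S_\tau$ containing $\infty$.
We write $g_\tau(z,\zeta)$ for its Green function, $g_\tau=g_\tau(\cdot,\infty)$,
$\omega_\tau$ for the harmonic measure at $\infty$, and $c_\tau=\capa S_\tau$.
Finally, put
$$
\Sigma_\tau=\sum_\zeta g_\tau(\zeta),
$$
where $\zeta$ runs over the critical points of $g_\tau$, counted with multiplicity.

\begin{theorem}\label{PW}
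For almost every $\tau$, the domain $\Omega_\tau$ is regular for the Dirichlet
problem and satisfies the Parreau--Widom condition $\Sigma_\tau<\infty$. Moreover,
$\int_0^T\Sigma_\tau\,d\tau<\infty$ for every $T$.
\end{theorem}

Now fix $T>0$ and impose the Szeg\H o condition:
\begin{equation}\label{Sz}
\log w\ \text{ is area integrable in a neighborhood of }S_T .
\end{equation}
Let $W=w/\sqrt\rho$. By \eqref{BR} below, $\log W\in L^1(\omega_\tau)$ for almost every
$\tau<T$. Let $U_\tau$ be its Poisson integral in $\Omega_\tau$. By Theorem~\ref{PW},
the function
$$
H_\tau=\log|\nabla g_\tau|+g_\tau+\sum_\zeta g_\tau(\cdot,\zeta)
$$
is also harmonic in $\Omega_\tau$, and $H_\tau(\infty)=\Sigma_\tau-\log c_\tau$.
\emph{From now on, $m=\lfloor n\tau\rfloor$.} The expected size of $\log|p_{m,n}|$ is
$$
u_{n,\tau}=nV_\tau+(m-n\tau)g_\tau+\tfrac12(H_\tau-U_\tau)+\tfrac14\log\frac n{2\pi^2}.
$$

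Since $e^{u_{n,\tau}}$ need not be the modulus of a single-valued function, we pass
to Widom's extremal problem. For $\e\ge0$, let $\Omega^\e_\tau=\{g_\tau>\e\}$. If $f$
is analytic in $\Omega_\tau^\e\setminus\{\infty\}$ and $f=O(z^m)$ at infinity, let
$[f]_\e^2$ be the value at $\infty$ of the least harmonic majorant of
$|f|^2e^{-2u_{n,\tau}}$ in $\Omega^\e_\tau$. Let $\Psi^\e=\Psi^\e_{n,\tau}$ minimize this
Hilbert norm among all $f=z^m+\dots$, and put $\psi^\e=\Psi^\e/[\Psi^\e]_\e$.

\begin{theorem}\label{main}
Under condition \eqref{Sz},
$$
\lim_{\e\to0+}\ \limsup_{n\to\infty}\int_0^T
\left|\log\frac{\|P_{m,n}\|_n}{[\Psi^\e]_\e}\right|d\tau=0 .
$$
\end{theorem}

\begin{corollary}
Assume \eqref{Sz} and let $t>0$.

{\rm(a)} For every $\eta>0$,
$$
\lim_{\e\to0+}\ \limsup_{n\to\infty}\
\Bigl|\Bigl\{\tau<T:\ \sup_{g_\tau\ge t}|p_{m,n}-\psi^\e|\,e^{-u_{n,\tau}}>\eta\Bigr\}\Bigr|=0 .
$$

{\rm(b)} On the set of $\tau<T$ for which $\Omega_\tau$ is finitely connected, one
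can take $\e=0$: both $\log(\|P_{m,n}\|_n/[\Psi^0]_0)$ and
$\sup_{g_\tau\ge t}|p_{m,n}-\psi^0|e^{-u_{n,\tau}}$ tend to $0$ in measure. In
particular, on the set where $\Omega_\tau$ is simply connected,
\begin{equation}\label{HW}
p_{m,n}=\Bigl(\frac n{2\pi^2}\Bigr)^{1/4}
\frac{\sqrt{\Phi_\tau'}\;\Phi_\tau^m\,e^{n\mathcal Q_\tau}}{D_\tau}\,(1+o(1)),
\end{equation}
where the supremum of the error over $\{|\Phi_\tau|\ge e^t\}$ tends to $0$ in
measure. Here $\Phi_\tau=z/c_\tau+\dots$ maps $\Omega_\tau$ conformally onto
$\{|z|>1\}$, and $\mathcal Q_\tau$ and $\log D_\tau$ are the analytic functions,
real at $\infty$, with real parts $V_\tau-\tau g_\tau$ and $\frac12U_\tau$.

{\rm(c)} If $M_n\to\infty$, then the integral of $|p_{m,n}|^2e^{-2nQ}w\,dA$ over the
$M_n/\sqrt n$-neighborhood of $\partial\Omega_\tau$ tends to $1$ in measure on $(0,T)$.
\end{corollary}

Convergence in measure means that $o(n)$ degrees may be exceptional. In this
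generality exceptions do occur. If $Q=|z|^2/2$ and $\mu$ is the area plus the length
on the unit circle, then $\|P_{n,n}\|_n^2$ exceeds the predicted value by a factor of
order $\sqrt n$. The Szeg\H o condition cannot be dropped either. If
$\int\log w\,d\sigma_T=-\infty$, then the geometric mean of the norms
$\|P_{k,n}\|_n$, $k<nT$, is of smaller order than for $\mu=dA$ (see the end of
Section~\ref{sec-main}). We do not know whether $\e=0$ is always allowed in
infinitely connected domains.

Let us place these statements among earlier results. For a fixed measure, the
Szeg\H o condition is known to give strong asymptotics on smooth systems of curves
(Widom \cite{W1}) and on homogeneous subsets of the line (Peherstorfer and
Yuditskii \cite{PY}). Nazarov, Volberg, and Yuditskii \cite{NVY} showed that a
Szeg\H o measure on the circle tolerates an arbitrary measure in the disk and a
Blaschke sequence of masses outside. Their paper is our starting point. It treats
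a two-dimensional measure without any smoothness, but the answer is determined by
a distinguished curve on which the measure has positive linear density. Here no
such curve is given, and the counterpart of the Blaschke condition holds
automatically.

For varying weights on an interval, Szeg\H o's theory was developed by Totik
\cite{T}; see also Denisov and Yattselev \cite{DY}. In the plane, formula \eqref{HW}
was obtained for special fields by Balogh, Bertola, Lee, and McLaughlin \cite{BBLM}.
The work closest to ours is that of Hedenmalm and Wennman \cite{HW}; see also
Hedenmalm \cite{H}. They prove \eqref{HW} for $\mu=dA$ when $Q$ is real analytic and
strictly subharmonic near the droplet and $\partial S_\tau$ is a smooth Jordan curve.
Under these hypotheses they get every degree and a complete expansion, which we do
not. Fixed weights of finite smoothness on smooth Jordan domains are studied by
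H\"ubner \cite{Hu}. We know of no earlier result for a general field with a
measurable weight or without a hypothesis on the droplet. Theorem~\ref{PW} is a
relative of the generic regularity theorems for the obstacle problem \cite{FRS},
which need a regular and nondegenerate $\rho$.

In \cite{NVY}, the norm is bounded from above by means of trial polynomials, which
the Koosis theorem keeps under control. We construct no trial polynomials. Instead
we bound each norm from below, bound the product of all the norms from above, and
check that the two bounds leave no room between them. The bound for the product is
proved in the Appendix. For regular data it is one half of the free energy
expansion of \cite{LS,BBNY}. Its proof builds on Donaldson's computation \cite{D}
and on Berman's use \cite{Be2} of Berndtsson's convexity theorem.

\section{Proof of Theorem \ref{PW}}

Throughout, $\tau$ stays in a bounded interval, and constants $C$ may depend on
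this interval and on $Q$. Green functions with pole at $\infty$ are extended to
$\C$ as subharmonic functions.

The function $V_t-V_\tau-(t-\tau)g_\tau$ is subharmonic and bounded above off $S_\tau$.
It is nonpositive quasi-everywhere on $S_\tau$, and so are its boundary limits.
Hence it is nonpositive almost everywhere. Thus
\begin{equation}\label{conc}
(t-s)g_t\le V_t-V_s\le(t-s)g_s\quad\text{a.e.},\qquad s<t.
\end{equation}
The sets $S_\tau$ increase, and \eqref{conc} shows that $\bigcap_{t>\tau}S_t=S_\tau$.
Summing \eqref{conc} over fine partitions, we get $V_t-V_s=\int_s^tg_\tau\,d\tau$.
This gives the formulas of Buyarov and Rakhmanov \cite{BR},
\begin{equation}\label{BR}
\sigma_T=\int_0^T\omega_\tau\,d\tau,\qquad F(t)-F(s)=-\int_s^t\log c_\tau\,d\tau .
\end{equation}
Since $\tau\le C|S_\tau|\le C\pi c_\tau^2$, the function $\log c_\tau$ is integrable at
$0$. Next, $Q-V_\tau$ is nonnegative, has locally bounded Laplacian, and vanishes on
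$S_\tau$. By Harnack's inequality,
\begin{equation}\label{quad}
0\le Q-V_\tau\le C\dist(\cdot,S_\tau)^2\quad\text{on bounded sets.}
\end{equation}

Put $\kappa(\tau)=1+\sup_{0<r\le1}r^{-1}\log(c_{\tau+r}/c_\tau)$. For large $\lambda$,
the increasing function $\log c_\tau$ has variation $O(\log\lambda)$ on
$(1/\lambda,T+1)$. The weak type maximal inequality gives
$|\{\tau<T:\kappa(\tau)>\lambda\}|\le C\lambda^{-1}\log\lambda$, so
$\log\kappa\in L^1(0,T)$. Fix $\tau$ with $\kappa=\kappa(\tau)<\infty$.

The main observation is that thickening the droplet by $r$ costs about as much
capacity as letting it grow for time $r$. Indeed, by \eqref{conc} and \eqref{quad},
$rg_{\tau+r}\le Q-V_\tau\le Cr^2$ within distance $8r$ of $S_\tau$. So the closed
$7r$-neighborhood $K'$ of $S_\tau$ satisfies
\begin{equation}\label{thick}
\log\capa K'\le\log c_{\tau+r}+Cr\le\log c_\tau+C\kappa r,\qquad 0<r\le1 .
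\end{equation}

By an \emph{$r$-cover} of $S_\tau$ we mean a finite union $K$ of closed disks of
radius $r$, no two of them tangent, whose set of centers is at Hausdorff distance
at most $r/2$ from $S_\tau$. Define $\Omega_K,g_K,\omega_K,\Sigma_K,H_K$ as we did for
$S_\tau$. The boundary $\Gamma$ of $\Omega_K$ consists of finitely many disjoint
piecewise circular Jordan curves without cusps. Near a corner, $|\nabla g_K|$ is
comparable to a power of the distance to it. Hence
\begin{equation}\label{HK}
d\omega_K=\frac{|\nabla g_K|}{2\pi}\,ds,\qquad
H_K\ \text{ is the Poisson integral of }\log|\nabla g_K| .
\end{equation}
(This identity is familiar from the work of Jones and Wolff \cite{JW}.) As $r\to0$,
the domains $\Omega_K$ exhaust $\Omega_\tau$, and their Green functions converge to
that of $\Omega_\tau$.

Choose a maximal $r$-separated set $\{a_i\}$ of centers, and let $b_i$ be the
supremum of $g_K$ over the disk $B(a_i,5r)$. As $g_K$ is subharmonic and vanishes on
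$B(a_i,r)$, the Poincar\'e inequality gives
$b_i^2\le C\int_{B(a_i,6r)}|\nabla g_K|^2dA$. These disks have bounded overlap and
lie in $K'$. Therefore
\begin{equation}\label{bi}
\sum_ib_i^2\le C\int_\C|\nabla(g_K-g_{K'})|^2dA
=2\pi C\log\frac{\capa K'}{\capa K}\le C\kappa r .
\end{equation}

In particular, $g_K\le C\sqrt{\kappa r}$ within distance $3r$ of $S_\tau$. If $K_j$ is a
$2^{-j}r$-cover, the maximum principle then gives
$g_{K_{j+1}}-g_{K_j}\le C\sqrt{\kappa2^{-j}r}$. Summing over $j$, we find that
$g_\tau\le C\sqrt{\kappa r}$ within distance $3r$ of $S_\tau$. So $\Omega_\tau$ is regular.

Let $\Gamma_i$ be the part of $\Gamma$ lying on the circles whose centers $a$ satisfy
$|a-a_i|<r$. Comparing $g_K$ with $b_i\log_2(|z-a|/r)$ in the annulus $r<|z-a|<2r$, we
get $|\nabla g_K|\le Cb_i/r$ on $\Gamma_i$. Jensen's formula gives
$\omega_K(\Gamma_i)\le Cb_i$. Hence $\int|\nabla g_K|\,d\omega_K\le C\kappa$ by
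\eqref{bi}, and by \eqref{HK}
$$
\Sigma_K-\log\capa K=\int\log|\nabla g_K|\,d\omega_K\le\log(C\kappa).
$$
By the Hurwitz theorem, $\Sigma_\tau\le\liminf_{r\to0}\Sigma_K\le C+\log\kappa(\tau)$.
This proves Theorem~\ref{PW}.

We shall also need to know that nothing is lost in the last limit.

\begin{lemma}\label{Hconv}
If $\kappa(\tau)<\infty$, then $\Sigma_K\le\Sigma_\tau$ for every $r$-cover $K$, and
$H_K\to H_\tau$ locally uniformly in $\Omega_\tau$ as $r\to0$.
\end{lemma}

\begin{proof}
For a regular domain and a noncritical level $t>0$, the number of critical points
in $\{g>t\}$ is one less than the number of components of $\{g\le t\}$. Every
component of $\{g_K\le t\}$ contains one of our disks, and hence a point of $S_\tau$.
So it contains a component of the smaller set $\{g_\tau\le t\}$. Integrating in $t$,
we get $\Sigma_K\le\Sigma_\tau$. Consequently $\Sigma_K\to\Sigma_\tau$.

Fix a small noncritical $t$. Remove from $H_K$ and $H_\tau$ the terms corresponding to
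critical points outside $\Omega_\tau^t$. What remains of $H_K$ converges in
$\Omega_\tau^t$ to what remains of $H_\tau$. The removed part of $H_K$ is nonnegative
and harmonic in $\Omega_\tau^t$, and its value at $\infty$ tends to
$\sum_{g_\tau(\zeta)<t}g_\tau(\zeta)$. It remains to apply Harnack's inequality and
let $t\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

We begin by rewriting the extremal problem. Let $\Omega\ni\infty$ be a regular
domain with Green function $g$ and finite Parreau--Widom sum $\Sigma$. For a
unimodular character $\chi$ of $\pi_1(\Omega)$, consider the multivalued analytic
functions $f$ with character $\chi$ and $|f(\infty)|=1$. Let $\nu(\Omega,\chi)$ be the
least possible value at $\infty$ of a harmonic majorant of $|f|^2$. It increases
with $\Omega$. By Widom's theorem \cite{W2}, every character admits such an $f$ with
$|f|\le e^\Sigma$. Thus
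\begin{equation}\label{nubound}
0\le\log\nu(\Omega,\chi)\le2\Sigma .
\end{equation}
Write $u_{n,\tau}=m\log|z|+\alpha_n(\tau)+o(1)$ at infinity, so that
\begin{equation}\label{alpha}
2\alpha_n(\tau)=2nF(\tau)-(2m+1-2n\tau)\log c_\tau+\Sigma_\tau-U_\tau(\infty)
+\tfrac12\log\frac n{2\pi^2}.
\end{equation}
Let $\chi_{n,\tau}$ be the character of the analytic function with modulus
$e^{-u_{n,\tau}}$, and put
$$
X_n(\tau)=\log\|P_{m,n}\|_n^2+2\alpha_n(\tau),\qquad
Y_n^\e(\tau)=\log[\Psi^\e]^2_\e+2\alpha_n(\tau)=\log\nu(\Omega_\tau^\e,\chi_{n,\tau}).
$$
These and the other functions of $\tau$ below are measurable, since the domains and
their Green functions depend on $\tau$ monotonically. We shall prove that, for every
$\e>0$,
\begin{gather}
\lim_{n\to\infty}\int_0^T(Y_n^\e-X_n)^+\,d\tau=0,\tag{A}\\
\limsup_{n\to\infty}\int_0^TX_n\,d\tau\le\int_0^T\Sigma_\tau\,d\tau,\tag{B}\\
\liminf_{n\to\infty}\int_0^TY^\e_n\,d\tau\ge\int_0^T\Sigma^{2\e}_\tau\,d\tau,
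\quad\text{where }\ \Sigma_\tau^t=\sum_\zeta(g_\tau(\zeta)-t)^+.\tag{C}
\end{gather}
Since $|X-Y|=X-Y+2(Y-X)^+$, these three statements give
$$
\limsup_{n\to\infty}\int_0^T|X_n-Y_n^\e|\,d\tau
\le\int_0^T(\Sigma_\tau-\Sigma_\tau^{2\e})\,d\tau .
$$
By Theorem~\ref{PW}, the right hand side tends to $0$ with $\e$, which is the
assertion of Theorem~\ref{main}.

\subsection*{Proof of (A)}
We want to bound the area integral $\|P\|_n^2$ from below by an integral over a
curve. Put $h=n^{-1/2}$, fix $\delta\in(0,1)$, and let $r=\delta h$. Let
$K=K_{n,\tau}$ be the union of the closed disks of radius $r$ centered at those
points of the lattice $\frac{\pi r}n(\Z+i\Z)$ that are within $\pi r/n$ of $S_\tau$.
Since $\pi^2$ is irrational, this is an $r$-cover for $n\ge7$.

The length of $\Gamma=\partial\Omega_K$ in any disk of radius $r$ is at most $Cr$. To see
this, split the centers into groups by a grid of cells of diameter $r/2$. The union
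of the disks in one group is star-shaped with respect to a disk of radius $r/2$, so
its perimeter is at most $Cr$.

For $q>0$, let $k^q(\xi)$ be the probability density proportional to
$e^{-2\pi q|\xi|^2}1_{\{|\xi|<1/\delta\}}$. For $y\in\Gamma$, let $q(y)$ be the larger of
$\delta$ and the mean of $\rho$ over $B(y,h)$. Set
\begin{gather*}
k_y(x)=n\,k^{q(y)}\Bigl(\frac{x-y}h\Bigr),\qquad
\Lambda(x)=\delta^2+h\int_\Gamma k_y(x)\,ds(y),\\
\ell_0(y)=\tfrac12\log2-\int\bigl[\log\Lambda+2n(Q-V_\tau(y))\bigr]k_y\,dA,\\
\ell(y)=\ell_0(y)+\int k_y\log w\,dA .
\end{gather*}
For any polynomial $P$, the sub-mean value property of $\log|P|$ and Jensen's
inequality give
$$
|P(y)|^2e^{-2nV_\tau(y)+\ell(y)}\le\sqrt2\int|P|^2e^{-2nQ}\,\frac{k_y}{\Lambda}\,w\,dA .
$$
Integrating over $\Gamma$, we obtain
\begin{equation}\label{trace}
\frac1{\sqrt{2n}}\int_\Gamma|P|^2e^{-2nV_\tau+\ell}\,ds
\le\int_{\dist(\cdot,\Gamma)<h/\delta}|P|^2e^{-2nQ}w\,dA\le\|P\|_n^2 .
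\end{equation}
This is useful because, on average over $\tau$, the function $\ell$ is close to
$\log W$. Note that $\log W\in L^1(\sigma_T)$, because $\rho$ and $\rho\log\rho$ are
bounded on $S_T$.

\begin{lemma}\label{ell}
If $\delta=\delta_n\to0$ slowly enough, then for every continuous $f$ on $\C$,
$$
\limsup_{n\to\infty}\int_0^T\!\!\int|\ell-f|\,d\omega_K\,d\tau\le\int|\log W-f|\,d\sigma_T .
$$
\end{lemma}

\begin{proof}
Keep $\delta$ fixed for now. We have $\delta^2\le\Lambda\le C_\delta$. The integral
$n\int(Q-Q(y))k_y\,dA$ is bounded, because $k_y$ is radial about $y$ and $\Delta Q$ is
bounded. Together with \eqref{quad}, this gives $|\ell_0|\le C_\delta$. Let $\bar k^q$
be the one-dimensional marginal of $k^q$. With $q=\max(\delta,\rho)$, put
$$
\varphi_\delta(\rho)=\tfrac12\log2-\int_\R\bar k^q\log(\delta^2+\bar k^q)
-\pi\rho\int|\xi|^2k^q\,dA-2\pi\rho\delta^2 .
$$
We shall see that this is the limit of $\ell_0$ near a flat piece of the boundary.

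\smallskip
\emph{Step 1: the averaged harmonic measure has bounded density.} Let
$$
f_n(x)=\frac1{\pi r^2}\int_0^T\omega_{K_{n,\tau}}(B(x,r))\,d\tau .
$$
Only those $\tau$ for which $S_\tau$ meets $B(x,3r)$ contribute. We have
$\omega_K(B(x,r))\le Cr^{-2}\int_{B(x,2r)}g_K\,dA$ and $g_K\le g_\tau$. If $S_s$ meets
$B(x,3r)$, then $\int_s^Tg_\tau\,d\tau\le Q-V_s\le Cr^2$ a.e.\ on $B(x,2r)$. Hence
$f_n\le C$. The supports of $f_n$ shrink to $S_T$, and $f_n\,dA\to\sigma_T$ weakly by
\eqref{BR}. Consequently,
\begin{equation}\label{weak}
\int\phi f_n\,dA\to\int\phi\,d\sigma_T\quad
\text{for every $\phi$ integrable near }S_T .
\end{equation}

\smallskip
\emph{Step 2: blow-ups.} Let $E$ be the set of Lebesgue points $x\in S_T$ of $\rho$
with $\rho(x)>0$. It carries $\sigma_T$. Let $x\in E$, and let $\tau_n\le T$ satisfy
$\dist(x,S_{\tau_n})=O(h)$. By \eqref{quad}, a subsequence of
$$
v_n(\xi)=n(Q-V_{\tau_n})(x+h\xi)
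$$
converges locally uniformly, and weakly in $W^{2,2}_{\rm loc}$, to some $v\ge0$. We
have $\Delta v_n=2\pi\rho(x+h\xi)1_{\{v_n>0\}}$, and $\Delta v=0$ a.e.\ on $\{v=0\}$.
So the only possible weak limit of $1_{\{v_n>0\}}$ is $1_{\{v>0\}}$. It follows that
$$
\Delta v=2\pi\rho(x)1_{\{v>0\}},\qquad
1_{\{v_n=0\}}\to1_{\{v=0\}}\ \text{ in }L^1_{\rm loc}.
$$
We use two known facts about nonnegative solutions of this equation in the whole
plane \cite{C,CKS}. First, $\{v=0\}$ is convex. Second, if this set has positive
density at infinity, then either $v\equiv0$ or $v=\pi\rho(x)\dist(\cdot,\Pi)^2$ for a
half-plane $\Pi$.

Suppose that the limit is such a half-plane solution, and that
$y_n\in\Gamma\cap B(x,r)$. The rescaled droplets, and with them the rescaled sets of
centers, converge to $\Pi$ in the local Hausdorff sense. So in any fixed large
square the rescaled $\Gamma$ is a graph, namely the upper envelope of circles of
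radius $\delta$. Its slope tends to $0$, and it converges to the line at distance
$\delta$ from $\Pi$. Therefore its length measure converges to that of the line.
Also, $q(y)\to q=\max(\delta,\rho(x))$ uniformly for $|y-x|=O(h)$. Hence the rescaled
$\Lambda$ tends to $\delta^2+\bar k^q$, evaluated at the distance to the line. Finally,
$$
2n(Q-V_{\tau_n})(y_n)\to2\pi\rho(x)\delta^2,\qquad
2n\int(Q-Q(y_n))k_{y_n}dA\to\pi\rho(x)\int|\xi|^2k^q\,dA .
$$
Thus $\ell_0(y_n)\to\varphi_\delta(\rho(x))$ in this case.

\smallskip
\emph{Step 3: most blow-ups are half-planes.} Let $e_n(x)$ be the supremum of
$|\ell_0(y)-\varphi_\delta(\rho(x))|$ over all $\tau\le T$ and $y\in\Gamma\cap B(x,r)$,
or $0$ if there are none. We claim that $\int_Ee_n\,dA\to0$.

Take $\eta>0$ and $L\ge24$. Call $x\in E$ \emph{thin} (for a given $n$) if, for some
$\tau\le T$,
$$
\dist(x,S_\tau)\le3h\quad\text{and}\quad|S_\tau\cap B(x,Lh)|\le\eta L^2h^2 .
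$$
Fix $x_0\in E$ and let $B=B(x_0,Lh/4)$. The droplets are nested. So, if $B$ contains
thin points, there is a single $\tau_n$ such that
$|S_{\tau_n}\cap B(x_0,Lh/2)|\le\eta L^2h^2$ and at least half of the thin points of $B$
(by area) are within $3h$ of $S_{\tau_n}$. For any blow-up $v$ at $x_0$ along these
$\tau_n$, the set $\{v=0\}\cap B(0,L/2)$ is convex and has area at most $\eta L^2$. Its
$4$-neighborhood then has area at most $\eta L^2+CL$. So the upper limit of the
proportion of thin points in $B$ is at most $C(\eta+1/L)$. Integrate this over
$x_0\in E$, and recall that the local averages of $1_E$ converge to $1_E$ in $L^1$.
We get
\begin{equation}\label{thin}
\limsup_{n\to\infty}|\{x\in E:x\text{ is thin}\}|\le C(\eta+1/L).
\end{equation}

On the other hand, for fixed $x\in E$ and $\eta$,
\begin{equation}\label{notthin}
\lim_{L\to\infty}\limsup_{n\to\infty}e_n(x)1_{\{x\text{ is not thin}\}}=0 .
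\end{equation}
If not, there are $\gamma>0$ and $L_j\to\infty$, and for each $j$ a sequence of triples
$(n,\tau,y)$ with $n\to\infty$ along which $x$ is not thin and
$|\ell_0(y)-\varphi_\delta(\rho(x))|\ge\gamma$. Let $v^{(j)}$ be a blow-up along this
sequence. Its zero set is convex, meets $\overline{B(0,3)}$, and has area at least
$\eta L_j^2$ in $B(0,L_j)$. By convexity, it has area at least $c\eta R^2$ in $B(0,R)$
for $6\le R\le L_j$. A diagonal sequence then has a blow-up $v$ whose zero set has
positive density at infinity. Moreover, $v\not\equiv0$, because $B(y,r/2)$ does not
meet $S_\tau$ and the indicators converge. So $v$ is a half-plane solution, and this
contradicts Step~2.

Since $e_n\le C_\delta$, the claim follows from \eqref{thin}, \eqref{notthin}, and
Fatou's lemma, on letting $L\to\infty$ and then $\eta\to0$.

\smallskip
\emph{Step 4: conclusion.} Put $\phi_\delta=\log w+\varphi_\delta(\rho)$. For
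$y\in\Gamma$ and $x\in B(y,r)$,
$$
|\ell(y)-f(y)|\le|\phi_\delta(x)-f(x)|+e_n(x)
+C_\delta\,n\!\!\int_{B(x,2h/\delta)}\!\!|\log w-\log w(x)|\,dA+o(1).
$$
Average over $x\in B(y,r)$ and integrate against $d\omega_K(y)\,d\tau$. On the right
this amounts to integration against $f_n\,dA$. The second term disappears in the
limit, by Step~3 on $E$ and by \eqref{weak} off $E$. The third one disappears because
$f_n\le C$ and translations are continuous in $L^1$. By \eqref{weak}, the upper limit
is at most $\int|\phi_\delta-f|\,d\sigma_T$.

As $\delta\to0$, the truncation in $k^q$ and the term $\delta^2$ become negligible,
uniformly for bounded $q\ge\delta$. The untruncated Gaussian has second moment
$1/(2\pi q)$, and its marginal has entropy $\frac12\log\frac e{2q}$. Therefore
$$
\varphi_\delta(\rho)=-\tfrac12\log q+\tfrac12(1-\rho/q)+o(1)
$$
uniformly for bounded $\rho\ge0$. Hence $\phi_\delta\to\log W$ in $L^1(\sigma_T)$. A
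diagonal argument over a countable dense family of functions $f$ finishes the proof.
\end{proof}

Take $\delta_n$ as in Lemma~\ref{ell}, and let $U_K$ be the Poisson integral of $\ell$
in $\Omega_K$. The Poisson integrals of a continuous $f$ in $\Omega_K$ converge to its
Poisson integral in $\Omega_\tau$. Choose $f$ close to $\log W$ in $L^1(\sigma_T)$ and use
Lemma~\ref{ell} and \eqref{BR}. We see that $U_K(\infty)\to U_\tau(\infty)$ in
$L^1(0,T)$. By Harnack's inequality, also $\sup_{\Omega^\e_\tau}|U_K-U_\tau|\to0$ in
measure. Now put
$$
\widetilde u=nV_\tau+(m-n\tau)g_K+\tfrac12(H_K-U_K)+\tfrac14\log\frac n{2\pi^2}.
$$
By Lemma~\ref{Hconv}, $\sup_{\Omega_\tau^\e}|\widetilde u-u_{n,\tau}|\to0$ in measure.
Also $(\widetilde u-u_{n,\tau})(\infty)\to0$ in $L^1(0,T)$, since
$0\le\Sigma_K\le\Sigma_\tau$ and $c_\tau\le\capa K\le C$.

Let $\deg P\le m$. By \eqref{HK}, the function $\log|P|-\widetilde u$ does not exceed
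the Poisson integral of its boundary values in $\Omega_K$. By Jensen's inequality, the
same is true of $|P|^2e^{-2\widetilde u}$. Again by \eqref{HK}, the left hand side of
\eqref{trace} is exactly $\int|P|^2e^{-2\widetilde u}d\omega_K$. So
$|P|^2e^{-2\widetilde u}$ has a harmonic majorant in $\Omega_K$ whose value at $\infty$ is
at most $\|P\|_n^2$. Restricting it to $\Omega_\tau^\e$, and evaluating it at $\infty$, we
get
\begin{equation}\label{lower}
\log^+\frac{[P_{m,n}]_\e}{\|P_{m,n}\|_n}\to0\ \text{ in measure},\qquad
\int_0^TX_n^-\,d\tau\to0 .
\end{equation}
Since $[\Psi^\e]_\e\le[P_{m,n}]_\e$, the function $(Y^\e_n-X_n)^+$ tends to $0$ in measure.
By \eqref{nubound}, it is at most $2\Sigma_\tau+X_n^-$. This proves (A).

\subsection*{Proof of (B)}
Let $\theta=\pi^{-1}(1+|z|^2)^{-2}$; we identify densities with the corresponding
measures. For a probability density $\sigma\le C\theta$ and a finite measure $\lambda$ on
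$\C$, put
\begin{gather*}
v_\sigma(z)=\int\log|z-x|\,d\sigma(x),\qquad I(\sigma)=\int v_\sigma\,d\sigma,\\
\cD_N(\sigma,\lambda)=\det\Bigl(\int z^j\bar z^ke^{-2(N-1)v_\sigma}d\lambda\Bigr)_{0\le j,k<N},\\
\cF_N(\sigma,\lambda)=\frac1N\log\cD_N(\sigma,\lambda)+(N-1)I(\sigma)+\frac12\log\frac N{2\pi^2}.
\end{gather*}

\begin{detineq}
Let $\lambda'$ be the density of the absolutely continuous part of $\lambda$. Then
$$
\limsup_{N\to\infty}\cF_N(\sigma,\lambda)\le
\cF(\sigma,\lambda):=\int\log\frac{\lambda'}{\sqrt\sigma}\,d\sigma+I(\sigma)\in[-\infty,\infty).
$$
\end{detineq}

We apply it with $\sigma=\sigma_T/T$ and $N=\lceil nT\rceil=nT+s_n$. Write $v=v_\sigma$ and
$I=I(\sigma)$. It suffices to consider subsequences along which $s_n\to s$. Since
$V_T=Tv+F(T)$,
$$
\prod_{k<N}\|P_{k,n}\|_n^2=e^{-2nNF(T)}\cD_N(\sigma,\lambda_n),\qquad
\lambda_n=e^{2(s_n-1)v-2n(Q-V_T)}\mu .
$$
The growth of $Q$ implies that $\lambda_n\le(1+o(1))\lambda$, where
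$\lambda=e^{2(s-1)v-2a(Q-V_T)}\mu$ is finite. As $Q=V_T$ on the support of $\sigma$, we
obtain
\begin{equation}\label{prod}
\frac1N\sum_{k<N}\log\|P_{k,n}\|^2_n+2nF(T)+(N-2s)I+\frac12\log\frac n{2\pi^2}
\le\int\log W\,d\sigma+o(1).
\end{equation}

Next, $\iint\log|x-y|\,d\omega_\tau(x)\,d\omega_t(y)=\log c_t$ for $\tau\le t$. So
\eqref{BR} gives
$$
T^2I=2\int_0^Tt\log c_t\,dt=2\int_0^TF\,d\tau-2TF(T),
$$
and therefore
$$
2n\int_0^{N/n}F\,d\tau=nT^2I+2NF(T)+o(1)=\frac Nn\bigl[2nF(T)+(N-2s)I\bigr]+o(1).
$$
The bounded functions $2m+1-2n\tau$ tend weakly to $0$, and
$\int_0^TU_\tau(\infty)\,d\tau=T\int\log W\,d\sigma$. In view of \eqref{alpha}, inequality
\eqref{prod} multiplied by $N/n$ says precisely that
$$
\int_0^{N/n}X_n\,d\tau\le\int_0^T\Sigma_\tau\,d\tau+o(1).
$$
Condition \eqref{Sz} survives a small increase of $T$, and so does \eqref{lower}. Hence
$\int_T^{N/n}X_n\,d\tau\ge-o(1)$, and (B) follows.

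\subsection*{Proof of (C)}
When the degree goes up by one, the character is multiplied by an almost fixed
factor. So we first compute the mean of $\log\nu$ along such a progression.

\begin{lemma}\label{mean}
Let $\Omega\ni\infty$ be bounded by $d$ disjoint analytic Jordan curves, and let $\beta$
be the character of the analytic function with modulus $e^{-g}$. Then
$$
\liminf_{J\to\infty}\ \inf_\chi\ \frac1J\sum_{j=0}^{J-1}\log\nu(\Omega,\chi\beta^j)\ge\Sigma .
$$
\end{lemma}

\begin{proof}
For $t\in\R^d$, let $h_t$ be the harmonic function equal to $t_i$ on the $i$-th curve,
and let $\chi_t$ be the character of the analytic function with modulus $e^{h_t/2}$.
Every character is of this form. Multiplication by that function shows that
$|\log\nu(\chi\chi_t)-\log\nu(\chi)|\le2\max|t_i|$, so $\nu$ is continuous on the torus
of characters. Therefore the averages in the statement converge uniformly to a
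continuous function $A(\chi)$, which has the same Haar mean as $\log\nu$.

By Widom's theorem \cite{W1}, the squared norm of the $j$-th monic orthogonal
polynomial for $e^{h_t}d\omega$ is
$(1+o(1))\,c^{2j}e^{h_t(\infty)}\nu(\chi_t\beta^j)$, where $c=\capa\partial\Omega$. So
the Gram determinant $\cD_J(t)$ of $1,\dots,z^{J-1}$ for this measure satisfies
$$
\tfrac1J\log\cD_J(t)-(J-1)\log c\to h_t(\infty)+A(\chi_t).
$$
By Heine's formula and H\"older's inequality, the left hand side is convex in $t$.
Since $h_t(\infty)$ is linear, $A(\chi_t)$ is a bounded convex function on $\R^d$. Thus
$A$ is constant.

Let $\mathcal B$ be the analytic function with modulus $\exp(-\sum_\zeta g(\cdot,\zeta))$,
and let $\chi_{\mathcal B}$ be its character. Let $f_1,f_2$ be extremal for $\chi$ and
$\chi_{\mathcal B}\chi^{-1}$. The poles of the single-valued function $f_1f_2/\mathcal B$
are cancelled by the zeros of $\partial g$, so the residue theorem gives
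$|\int f_1f_2\mathcal B^{-1}d\omega|=e^\Sigma$. Hence
$\nu(\chi)\nu(\chi_{\mathcal B}\chi^{-1})\ge e^{2\Sigma}$, and the Haar mean of $\log\nu$
is at least $\Sigma$.
\end{proof}

Let $A_J(\tau)$ be the infimum in Lemma~\ref{mean} for the domain $\Omega_\tau^{2\e}$.
Applying the lemma to $\Omega_\tau^t$ with noncritical $t\downarrow2\e$, we get
$\liminf_JA_J(\tau)\ge\Sigma_\tau^{2\e}$.

Fix $j$ and let $\tau'=\tau+j/n$. As $n\to\infty$, the domains $\Omega_{\tau'}$ exhaust
$\Omega_\tau$. So $g_{\tau'}-g_\tau\to0$ uniformly on $\Omega_\tau^{2\e}$, and
$\Omega_\tau^{2\e}\subset\Omega_{\tau'}^\e$ for large $n$. By \eqref{conc},
$$
|u_{n,\tau'}-u_{n,\tau}-jg_\tau|\le(j+1)|g_{\tau'}-g_\tau|
+\tfrac12|(H_{\tau'}-U_{\tau'})-(H_\tau-U_\tau)| .
$$
The supremum of the last term over $\Omega_\tau^{2\e}$ tends to $0$ in measure. Indeed,
take a countable base of spherical disks. For each of their closures $D$, the map
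$\tau\mapsto(H_\tau-U_\tau)|_D\in C(D)$ is measurable on the interval
$\{\tau:D\subset\Omega_\tau\}$, so its translates converge to it in measure. For each
$\tau$, finitely many disks $D\subset\Omega_\tau$ cover $\Omega_\tau^{2\e}$.

It follows that
$Y_n^\e(\tau+j/n)\ge\log\nu(\Omega_\tau^{2\e},\chi_{n,\tau}\beta^j)-o(1)$, where $o(1)$
tends to $0$ in measure. Since $Y^\e_n\ge0$, Fatou's lemma gives
$$
\liminf_{n\to\infty}\int_0^TY_n^\e\,d\tau
\ge\liminf_{n\to\infty}\int_0^{T-J/n}\frac1J\sum_{j<J}Y_n^\e(\tau+j/n)\,d\tau
\ge\int_0^TA_J\,d\tau .
$$
Letting $J\to\infty$ and using Fatou's lemma once more, we get (C). This finishes the
proof of Theorem~\ref{main}.

\medskip
Let us justify the remark about the Szeg\H o condition made in the introduction. The
derivation of \eqref{prod} did not use \eqref{Sz}. So if $\int\log w\,d\sigma_T=-\infty$,
the left hand side of \eqref{prod} tends to $-\infty$. For $\mu=dA$ it is bounded
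below, by \eqref{lower} and the computation in the proof of (B).

\section{Proof of Corollary}

The function $\Psi^\e$ is orthogonal, for the norm $[\,\cdot\,]_\e$, to every $f$ of
finite norm with $f=O(z^{m-1})$. In particular, it is orthogonal to
$P_{m,n}-\Psi^\e$. Hence
$$
[p_{m,n}-\psi^\e]_\e^2=\frac{[P_{m,n}]^2_\e}{\|P_{m,n}\|_n^2}+1
-2\frac{[\Psi^\e]_\e}{\|P_{m,n}\|_n}.
$$
By \eqref{lower} and Theorem~\ref{main}, this tends to $0$ in measure as $n\to\infty$
and then $\e\to0$. For $\e\le t/2$, Harnack's inequality in $\Omega_\tau^{t/2}$ gives
$|f|e^{-u_{n,\tau}}\le C(\tau,t)[f]_\e$ on $\{g_\tau\ge t\}$. This proves (a).

By a normal families argument, $\nu(\Omega_\tau^\e,\chi)\uparrow\nu(\Omega_\tau,\chi)$ as
$\e\downarrow0$. If the regular domain $\Omega_\tau$ is finitely connected, all these
functions are continuous in $\chi$, as in the proof of Lemma~\ref{mean}. By Dini's
theorem, $Y_n^0-Y_n^\e\to0$ as $\e\to0$, uniformly in $n$. The same orthogonality gives
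$$
[\psi^0-\psi^\e]_\e^2\le2-2e^{(Y_n^\e-Y_n^0)/2}.
$$
So the first assertion of (b) follows from (a) and Theorem~\ref{main}. The argument
applies equally to infinitely connected domains for which $\nu(\Omega_\tau,\cdot)$ is
continuous. If $\Omega_\tau$ is simply connected, then $H_\tau=\log|\Phi_\tau'|$ and
$|\psi^0|=e^{u_{n,\tau}}$, which gives \eqref{HW}.

For (c), let $\delta_n$ decrease so slowly that $1/\delta_n+2\le M_n$ for large $n$. The
first relation in \eqref{lower} remains true if $\|P_{m,n}\|_n^2$ is replaced by the
middle term of \eqref{trace}. That term is thus at least $(1-o(1))[\Psi^\e]_\e^2$, and it
is an integral over a subset of the $M_n/\sqrt n$-neighborhood of $\partial\Omega_\tau$.
Now apply Theorem~\ref{main}.

\section{Appendix: Proof of the determinant inequality}

We work on the Riemann sphere. Let $\mathcal L$ be the class of subharmonic functions
$u$ on $\C$ with $u-v_\theta$ bounded, where $v_\theta=\frac12\log(1+|z|^2)$. The formula
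\begin{equation}\label{energy}
\cE(v_\sigma+\phi)=\tfrac12I(\sigma)+\int\phi\,d\sigma-\frac1{4\pi}\int|\nabla\phi|^2dA
\end{equation}
defines a functional on $\mathcal L$; integration by parts shows that it does not
depend on the choice of $\sigma$. Put
\begin{gather*}
L_N(u)=\frac1N\log\det\Bigl(\int z^j\bar z^ke^{-2(N+1)u}dA\Bigr)_{0\le j,k<N},\\
\cG_N(u)=L_N(u)+2(N+1)\cE(u)+\tfrac12\log\frac N{2\pi^2},\qquad
\cG(\sigma)=-I(\sigma)-\tfrac12\int\log\sigma\,d\sigma .
\end{gather*}
For $\lambda_\sigma=e^{-4v_\sigma}dA$, we have
$\cF_N(\sigma,\lambda_\sigma)-\cF(\sigma,\lambda_\sigma)=\cG_N(v_\sigma)-\cG(\sigma)$.

The \emph{Bergman density} $\mathsf B_N$ of a weight is the weight multiplied by the sum
of the squared moduli of its first $N$ orthonormal polynomials. We need two known
theorems.

\smallskip
(i) \emph{The Tian--Catlin--Zelditch--Lu expansion} (see \cite[Chapter 4]{MM}). If
$\sigma/\theta$ is smooth and positive on the sphere, then for the weight
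$e^{-2(N+1)v_\sigma}$,
$$
N\sigma-\mathsf B_N=R_\sigma+O(\theta/N),\qquad
R_\sigma=-\frac1{8\pi}\Delta(\log\sigma+4v_\sigma).
$$
The error is uniform on smooth compact families of such $\sigma$.

\smallskip
(ii) \emph{Geodesics and Berndtsson's theorem} (\cite{B1,B2}; see also \cite{Be2}). Any
$u_0,u_1\in\mathcal L$ are joined by a curve $u_t\in\mathcal L$, $0\le t\le1$, with the
following properties: $u_t(z)$ is convex and uniformly Lipschitz in $t$, the function
$\cE(u_t)$ is affine, and $L_N(u_t)$ is concave for every $N$.

\smallskip
\emph{Step 1: $\sigma/\theta$ is smooth and positive, and $\lambda=\lambda_\sigma$.} We have
$$
\cD_N(\theta,\theta)=\prod_{k<N}\frac{k!\,(N-1-k)!}{N!},\qquad I(\theta)=\tfrac12,\qquad
\int\log\theta\,d\theta=-2-\log\pi .
$$
Use Stirling's formula together with
$\sum_{k<N}\log k!=\frac{N^2}2\log N-\frac34N^2+\frac N2\log2\pi+O(\log N)$. We get
$\cF_N(\theta,\theta)\to-\frac12-\frac12\log\pi=\cF(\theta,\theta)$. Since
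$\lambda_\theta=\pi\theta$, this means that $\cG_N(v_\theta)\to\cG(\theta)$.

Let $\sigma_t=(1-t)\theta+t\sigma$ and $\phi=v_\sigma-v_\theta$. By (i), uniformly in $t$,
\begin{multline*}
\frac d{dt}\cG_N(v_{\sigma_t})=\frac{2(N+1)}N\int\phi\,(N\sigma_t-\mathsf B_N)\,dA
\ \to\ 2\int\phi R_{\sigma_t}dA\\
=-\frac12\int(\log\sigma_t+4v_{\sigma_t})\,d(\sigma-\theta)=\frac d{dt}\cG(\sigma_t).
\end{multline*}
Hence $\cG_N(v_\sigma)\to\cG(\sigma)$.

\smallskip
\emph{Step 2: $c\theta\le\sigma\le C\theta$ with $c>0$, and $\lambda=\lambda_\sigma$.} Define
$\sigma_0$ by applying the spherical heat semigroup at time $\delta^2$ to $\sigma/\theta$.
Then $c\theta\le\sigma_0\le C\theta$ and $|R_{\sigma_0}|\le C\delta^{-2}\sigma_0$. Put
$\phi=v_\sigma-v_{\sigma_0}$. Expanding $\sigma/\theta\in L^2(\theta)$ in spherical harmonics
$f_l$, we find
\begin{equation}\label{small}
\int|\nabla\phi|^2dA=C\sum_{l\ge1}\frac{(1-e^{-\delta^2l(l+1)})^2}{l(l+1)}\|f_l\|_2^2
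=o(\delta^2),\qquad\delta\to0 .
\end{equation}

Join $u_0=v_{\sigma_0}$ to $u_1=v_\sigma$ as in (ii), and let $\dot u$ be the right
derivative of $u_t$ at $t=0$. It is bounded, and $\dot u\le\phi$ by convexity. By
\eqref{energy},
$$
\cE(u_1)-\cE(u_0)=\frac{\cE(u_t)-\cE(u_0)}t\le\int\frac{u_t-u_0}t\,d\sigma_0
\to\int\dot u\,d\sigma_0\qquad(t\to0).
$$
Using \eqref{energy} again, we deduce that
$\int(\phi-\dot u)\,d\sigma_0\le\frac1{4\pi}\int|\nabla\phi|^2dA$. The concave function
$L_N(u_t)$ lies below its tangent at $0$. So
$$
\cG_N(u_1)-\cG_N(u_0)\le\frac{2(N+1)}N\int\dot u\,(N\sigma_0-\mathsf B_N)\,dA,
$$
where $\mathsf B_N$ corresponds to $u_0$. By (i) and Step 1,
\begin{align*}
\limsup_{N\to\infty}\cG_N(v_\sigma)&\le\cG(\sigma_0)+2\int\dot u\,R_{\sigma_0}dA\\
&\le\cG(\sigma_0)+2\int\phi R_{\sigma_0}dA+C\delta^{-2}\int|\nabla\phi|^2dA .
\end{align*}
Let $\delta\to0$. The first term tends to $\cG(\sigma)$, and the last one tends to $0$ by
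\eqref{small}. The middle term equals
$-\frac12\int(\log\sigma_0+4v_{\sigma_0})\,d(\sigma-\sigma_0)$. It tends to $0$, because
the integrand is uniformly bounded and $\sigma_0\to\sigma$ in $L^1$.

\smallskip
\emph{Step 3: the same $\sigma$, and any $\lambda$.} First let $\lambda=e^\phi\lambda_\sigma$
with $\phi$ continuous on the sphere, and let $\mathsf B_N$ be the Bergman density of
$e^{\phi-2(N+1)v_\sigma}$. We use the local estimate familiar from \cite{Be1}. At a
Lebesgue point $x$ of $\sigma$, the mean of $v_\sigma$ over the circle $|z-x|=t$ is
$v_\sigma(x)+(\frac\pi2\sigma(x)+o(1))t^2$. Jensen's inequality on these circles gives
$$
\int|P|^2e^{\phi-2(N+1)v_\sigma}dA\ge
\frac{1-o(1)}{N\sigma(x)}\,|P(x)|^2e^{\phi(x)-2(N+1)v_\sigma(x)},
$$
uniformly in $P$. Thus $\limsup\mathsf B_N/N\le\sigma$ a.e. The same argument on a disk of
radius $N^{-1/2}$, after a rotation of the sphere, gives $\mathsf B_N\le CN\theta$
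everywhere for large $N$, with $C$ independent of $\phi$. As $\int\mathsf B_N\,dA=N$, we
conclude that $\mathsf B_N/N\to\sigma$ in $L^1$. Applying this to $t\phi$, we see that
$\frac d{dt}\cF_N(\sigma,e^{t\phi}\lambda_\sigma)\to\int\phi\,d\sigma$ boundedly. So the
inequality holds for $\lambda=f\theta$ whenever $f$ is continuous and positive on the
sphere.

For general $\lambda$, with singular part $\lambda_s$, apply the inequality
$\log\det M\le\operatorname{tr}M-N$ to the Gram matrix for $\lambda$ in a basis that is
orthonormal for $f\theta$. We get
$$
\cF_N(\sigma,\lambda)\le\cF_N(\sigma,f\theta)+\int\frac{\mathsf B_N}{Nf\theta}\,d\lambda-1,
$$
and hence
$$
\limsup_{N\to\infty}\cF_N(\sigma,\lambda)\le\cF(\sigma,f\theta)
+\int\frac{\lambda'}{f\theta}\,d\sigma+C\int\frac{d\lambda_s}f-1 .
$$
By bounded convergence almost everywhere for $\sigma+\lambda$, this extends to all Borel
$f$ bounded away from $0$ and $\infty$. Take $f=b$ on a set of zero area carrying
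$\lambda_s$, and $f=\min(b,\max(\lambda'/\theta,\eta))$ elsewhere. Letting $b\to\infty$ and
then $\eta\to0$, we obtain the required bound.

\smallskip
\emph{Step 4: any $\sigma\le C\theta$.} We add a small proportion of variables spread over
the whole sphere. Put $G_\sigma(x,y)=\log|x-y|-v_\sigma(x)-v_\sigma(y)+I(\sigma)$. By
Heine's formula,
$$
Z_N(\sigma,\lambda):=\int\exp\sum_{i\ne j}G_\sigma(x_i,x_j)\,d\lambda^{\otimes N}
=N!\,e^{N(N-1)I(\sigma)}\cD_N(\sigma,\lambda).
$$
Thus $\frac1N\log Z_N=\cF_N+\frac12\log N+c_0+o(1)$ with an absolute constant $c_0$.

Let $\sigma_\e=(1-\e)\sigma+\e\theta$. Let $\phi$ be the bounded function
$v_\theta-v_\sigma$ plus the constant that makes $\int\phi\,d\sigma=0$, and let
$b=\int\phi\,d\theta$. Then, for $0\le\e\le1$,
$$
G_{\sigma_\e}(x,y)=G_\sigma(x,y)-\e\phi(x)-\e\phi(y)+\e^2b,\qquad
\int G_\sigma(x,y)\,d\theta(y)=\phi(x).
$$
Fix a small $\e$, and choose an integer $M$ so that $\gamma=M(1-\e)-N\e$ lies in $[0,1]$.
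Passing to a subsequence, we may assume that $\gamma\to\gamma_0$.

Fix $x_1,\dots,x_N$. Let $(y_1,\dots,y_M)$ be random, with law
$Z_M(\theta,\theta)^{-1}\exp\sum G_\theta(y_i,y_j)\,d\theta^{\otimes M}$. This law is
invariant under rotations of the sphere, so each $y_j$ has distribution $\theta$. Let
$\mathcal S$ be the sum of $G_{\sigma_\e}$ over all ordered pairs of distinct points among
the $N+M$ points $x_i,y_j$. The two identities above give
\begin{multline*}
\mathbb E\Bigl[\mathcal S-\sum_{i\ne j}G_\theta(y_i,y_j)\Bigr]\\
=\sum_{i\ne j}G_\sigma(x_i,x_j)+2(\gamma+\e)\sum_i\phi(x_i)
+b\bigl(\gamma^2-N\e^2-M(1-\e)^2\bigr).
\end{multline*}
By Jensen's inequality, $\int e^{\mathcal S}d\theta^{\otimes M}$ is at least
$Z_M(\theta,\theta)$ times the exponential of this expression. Put
$\lambda_\e=e^{-2(\gamma_0+\e)\phi}\lambda+\e\theta$. Integrating the variables $x_i$ against
the first summand and the variables $y_j$ against the second, we get, for large $N$,
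$$
Z_{N+M}(\sigma_\e,\lambda_\e)\ge\e^Me^{-C\e N}Z_M(\theta,\theta)\,Z_N(\sigma,\lambda).
$$
Step 3 applies to $\sigma_\e$, and $Z_M(\theta,\theta)$ was computed in Step 1. Hence, along
our subsequence,
$$
\limsup_{N\to\infty}\cF_N(\sigma,\lambda)
\le\frac{\cF(\sigma_\e,\lambda_\e)}{1-\e}+C\e\log\frac1\e .
$$
Finally, $\int\phi\,d\sigma_\e=O(\e)$, so
$\int\log\lambda_\e'\,d\sigma_\e\le\int\log(\lambda'+C\e\theta)\,d\sigma_\e+O(\e)$, uniformly
in $\gamma_0$. The upper limit of this as $\e\to0$ is at most $\int\log\lambda'\,d\sigma$.
Since $I(\sigma_\e)\to I(\sigma)$ and
$\int\log\sigma_\e\,d\sigma_\e\to\int\log\sigma\,d\sigma$, the determinant inequality follows.

\end{document}
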